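\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ran}{ran}
\newcommand{\N}{\mathbb{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\Li}{\mathscr{L}_\infty}
\newcommand{\mc}[1]{\mathcal{#1}}

\begin{document}

\title[The feedback method and $\Li$-saturated spaces]{Trees of Bourgain--Delbaen cubes, the feedback method and $\Li$-saturated spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

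Our aim is to answer in the negative a problem attributed to H.~P.~Rosenthal and recorded by Argyros and Motakis in \cite{AM2}. A Banach space is \emph{$\Li$-saturated} if each of its subspaces contains an $\Li$ subspace. The problem asks whether every such space contains $c_0$.

Throughout, scalars are real and subspaces are closed and infinite dimensional. A separable space is $\mathscr L_{\infty,\lambda}$ if it is the closure of an increasing union of finite dimensional spaces $F$, each $\lambda$-isomorphic to $\ell_\infty^{\dim F}$. It is $\Li$ if this holds for some $\lambda$. The main result is the following.
\begin{itemize}
\item There is a Banach space $\X$ with a bimonotone basis, not containing $c_0$, in which every subspace contains an $\mathscr L_{\infty,\lambda}$ subspace. Here $\lambda$ is an absolute constant.
\end{itemize}
Such a space contains neither $\ell_1$ nor a reflexive subspace, and hence no unconditional basic sequence. Nevertheless each of its subspaces has a further subspace with local unconditional structure, in the sense of Gordon and Lewis, and with the Dunford--Pettis property. A suitable subspace of $\X$ gives a second example.
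\begin{itemize}
\item There is a hereditarily indecomposable (HI) space with dual isomorphic to $\ell_1$, in which every subspace contains a further subspace with dual isomorphic to $\ell_1$.
\end{itemize}

The next three subsections describe the earlier work, the $\Li$ subspaces of $\X$, and the method that excludes $c_0$.

\subsection{Spaces without reflexive subspaces}
The first space containing no $c_0$, no $\ell_1$ and no reflexive subspace is due to Gowers \cite{G1}. Argyros, Arvanitakis and Tolias \cite{AAT} obtained HI examples by their attractors method, which reproduces a coded tree of special sequences inside every subspace. In these examples reflexivity fails because a James tree structure is present everywhere.

The $\Li$ spaces of Bourgain and Delbaen \cite{BD} do not contain $c_0$, and neither does the space of Argyros and Haydon \cite{AH}. However, these are saturated with copies of $\ell_1$ or with reflexive spaces. Bourgain \cite{B} asked whether every $\Li$ space contains $c_0$, $\ell_1$ or a reflexive subspace. Argyros and Motakis \cite{AM2} constructed a counterexample, and this is the result closest to ours. They showed that their space is not $\Li$-saturated and left Rosenthal's problem open. In all these constructions the $\Li$ structure is imposed once, on the whole space. We have to reproduce it in every subspace.

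\subsection{Trees of Bourgain--Delbaen cubes}
Let $(y_k)$ be a basic sequence with coordinate functionals $y_k^*$, and let $c_k$ be a linear combination of $y_1^*,\dots,y_{k-1}^*$. As in \cite{BD}, consider in $[y_1,\dots,y_n]$ the cube given by
\[ |y_k^*(v)+c_k(v)|\le 1\qquad(k\le n). \]
If these cubes and the functionals $y_k^*+c_k$ are uniformly bounded, then $(y_k)$ spans an $\Li$ space. We attach such cubes to the nodes of a tree defined by a coding of Maurey--Rosenthal type \cite{MR}. Only bounded functionals are used as $c_k$, and only functionals bounded on all the cubes are admitted to the norming set. Every infinite branch then spans an $\Li$ space. The idea of restricting a norming set so that special vectors stay bounded comes from \cite{AM1,AM2}.

The difficulty is to show that enough functionals survive. Following Schlumprecht \cite{S} and Gowers and Maurey \cite{GM}, we would like to use sums $\frac1{m_j}(f_1+\dots+f_{n_j})$ with $n_j\gg m_j$. Such a sum may be very large on the cubes of any branch on which many of the $f_i$ act. There is no bound for the number of these branches, since the span of each branch contains further branches.

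\subsection{The feedback method}
On a cube, the coordinate $y_k^*$ equals $-c_k$ up to an error of $1$. A functional supported far to the right can therefore read the value of an earlier functional and cancel it. We admit functionals in finite families, called \emph{systems}. A system must contain functionals which perform any prescribed reading on all branches at once. On each branch, the strength of the reading must be comparable to the action of the whole system.

To add many systems, we let each of them read the sum formed so far. This keeps the sum bounded. The main point is that the result must again be a system, with uniform constants, since the construction is iterated to arbitrary depth. On each branch the new system first performs the reading requested from outside. Once that reading has reached full strength, it reads four times its own error instead. This prevents the errors from accumulating.

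Section 1 defines $\X$, and Section 2 shows that branches span $\Li$ spaces. Section 3 contains the feedback construction. In Section 4 we find branches in block subspaces and prove the results stated above. The standard estimates for rapidly increasing sequences are proved in Appendix A.

\section{The tree, the systems and the space $\X$}

In this section we define the norm together with the tree. Elements of $c_{00}$ serve both as vectors and as functionals. Intervals are finite intervals of $\N$. We write $Ex$ for the restriction of $x$ to $E$, and $\ran x$ for the smallest interval containing $\supp x$. A vector is \emph{rational} if its coordinates are rational.

Put $C=2000$ and $N_0=2$, and for $j\ge1$ put
\begin{gather*}
D_j=49^{j^2}+3,\qquad \e_j=(10^6D_jN_{j-1})^{-1},\qquad m_j=\e_j^{-2},\\
n_j=N_{j-1}^{2m_j},\qquad N_j=D_jn_j,\qquad \gamma_j=2+2^{1-j}.
\end{gather*}
Fix $\nu:\N\to\N$ taking each value infinitely often. Choose $L_1<L_2<\cdots$ so that $\nu$ takes all the values $1,\dots,49^j$ on $(j,L_j]$. Fix also an injection $\sigma$ from the finite block sequences of nonzero rational vectors into the \emph{odd} positive integers, such that $\sigma(\emptyset)=1$ and $\sigma(y_1,\dots,y_n)>\max\supp y_n$.

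The following five definitions form one simultaneous recursion. Its order is explained in Remark \ref{recursion}.

\begin{definition}\label{nodes}{\bf (nodes)}
A \emph{node} is a finite, possibly empty, sequence $t=(y_1,\dots,y_n)$ in which each $y_k$ is $l_k$-exact (Definition \ref{exact}), where $l_k=\sigma(y_1,\dots,y_{k-1})$. The numbers $l_k$ are the \emph{weights} of $t$. An $l$-exact vector is nonzero, rational and supported beyond $l$. Hence
\[ l_1<\supp y_1<l_2<\dots<\supp y_n<\sigma(t). \]
The nodes form a tree $T$ under the initial segment order $\preceq$. Let $T_q=\{t\in T:\sigma(t)\le q\}$. If $t$ is a node or an infinite branch, $t[q]$ denotes its longest initial segment in $T_q$.

Let $F_t$ be the span of the vectors of $t$, with coordinate functionals $y_k^*$. For $s\preceq t$ let $P_s:F_t\to F_s$ be the natural projection. We regard functionals on $F_s$ as functionals on $F_t$ by composing with $P_s$. For $v\in F_t$ set
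\[ v^{>j}=\sum_{l_k>j}y_k^*(v)y_k,\qquad v^{=j}=\sum_{l_k=j}y_k^*(v)y_k. \]
The node $t$ will always be clear from the context.
\end{definition}

Since $\sigma$ is injective, $\sigma(s)$ is a weight of $t$ exactly when $s$ is a proper initial segment of $t$.

\begin{definition}\label{cubes}{\bf (cubes, dictionaries and states)}
Each node $t$ has a \emph{cube} $Q_t\subset F_t$ and a \emph{dictionary} $\mc D_t$, which is a finite list of functionals on $F_t$. For the empty node both are $\{0\}$. Suppose that $t$ is obtained by appending $y_k$ to $s$. Let $c_k$ be the $\nu(k)$-th entry of $\mc D_s$, or $0$ if there is no such entry, and put
\[ Q_t=\{v+ay_k:\ v\in Q_s,\ |a+c_k(v)|\le1\}. \]
For $\psi\in F_t^*$ write $|\psi|_t=\max_{Q_t}|\psi|$. Call $\psi$ \emph{admissible} if
\[ |\psi|_t\le24\qquad\text{and}\qquad|\psi(v)|\le8\|v\|\ \text{ for all } v\in F_t. \]
Extend the list $\mc D_s$ to a maximal list $\mc D_t$ of admissible functionals whose mutual $|\cdot|_t$-distances exceed $1$.

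A \emph{$p$-state} is a family $\Psi=(\Psi_s)_{s\in T_p}$ with $\Psi_s\in\mc D_s$. For $v\in Q_t$ we write $\Psi(v)=\Psi_{t[p]}(v)$. If $p\le q$, we identify $\Psi$ with the $q$-state $(\Psi_{s[p]})_{s\in T_q}$. This does not change the values $\Psi(v)$.
\end{definition}

\begin{definition}\label{systems}{\bf (systems)}
A system has a weight $w\in\N\cup\{\infty\}$ and an interval $I$, and is a nonempty finite set of functionals supported in $I$. We denote by $W_w(I)$ the absolutely convex hull of all systems of weight $w$ on subintervals of $I$.

The systems of weight $\infty$ on $I$ are the nonempty subsets of $\{0\}\cup\{\pm e_n^*:n\in I\}$. The other systems are generated inductively by the following rule. A nonempty finite set $K$ is a system of weight $j\in\N$ on $I$ if it satisfies (S1) and (S2).
\begin{enumerate}
\item[(S1)] Each $f\in K$ has the form $\frac1{m_j}\sum_{i=1}^df_i$, where $0\le d\le N_j$ and $f_i\in W_{w_i}(E_i)$. Here $E_1<\dots<E_d$ are subintervals of $I$, and the weights satisfy $j<w_i\le\infty$ and $w_{i+1}>\max E_i$.
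\item[(S2)] Let $E\subset I$ be an interval with $q=\max E>j$. Then there are a function $\alpha:T_q\to[0,1]$, vanishing on nodes of length less than $L_j$, and functionals $\rho_\Psi\in K$, one for each $j$-state $\Psi$, such that
\begin{align}
|Ef(v^{>j})|&\le60\,\alpha(t)+\e_j,\label{sa}\\
|E\rho_\Psi(v^{>j})+\alpha(t)\Psi(v)|&\le\gamma_j\,\alpha(t)+\e_j\label{sb}
\end{align}
for all $t\in T_q$, $v\in Q_t$, $f\in K$ and $\Psi$.
\end{enumerate}
We call $\alpha$ a \emph{gain}, and the $\rho_\Psi$ \emph{responses}, of $K$ on $E$.
\end{definition}

Induction on the generation of systems gives two facts. If $K$ is a system on $I$ and $E\subset I$, then $\{Ef:f\in K\}$ is a system of the same weight on $E$. Also, the coordinates of a functional in $W_j(I)$ are at most $1/m_j$ in modulus.

\begin{definition}{\bf (the norm)}
For $x\in c_{00}$ put
\[ \|x\|_w=\sup_I\sup_{f\in W_w(I)}f(x),\qquad \|x\|_{>j}=\sup_{j<w\le\infty}\|x\|_w,\qquad \|x\|=\|x\|_{>0}. \]
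The space $\X$ is the completion of $(c_{00},\|\cdot\|)$.
\end{definition}

The first supremum may be restricted to $I=\ran x$. Restriction to an interval decreases each of these seminorms, and $\|\cdot\|_\infty$ is the usual supremum norm. Thus $(e_n)$ is a normalized bimonotone basis of $\X$.

\begin{definition}\label{exact}{\bf (exact vectors)}
A nonzero rational vector $y$ with $l<\min\supp y$ is \emph{$l$-exact} if the following hold.
\begin{enumerate}
\item[(E1)] $\|y\|_{>l}\le1/m_l$, $\|y\|_l\le C$, and $\|y\|_w\le C/m_w$ for $w<l$.
\item[(E2)] On $I=(l,\max\supp y]$ there is a system of weight $l$ containing a functional $g$ with $g(y)\ge1$. Moreover its gain and responses on $I$ can be chosen so that $|\rho_\Psi(y)|\le1/m_l$ for every $l$-state $\Psi$.
\end{enumerate}
In particular $\|y\|\ge1$.
\end{definition}

\begin{remark}\label{recursion}
The recursion runs over $q=1,2,\dots$. The vectors of a node in $T_q$ are supported in $[1,q-1]$. Hence $T_q$, with its cubes and dictionaries, is determined by the norms and the exact vectors on $[1,q-1]$. This determines the systems on subintervals of $[1,q]$, because (S2) involves only nodes in $T_q$ and $j$-states with $j<q$. These systems determine the norms and the exact vectors on $[1,q]$.

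The extension in Definition \ref{cubes} is possible. Indeed $P_sQ_t=Q_s$ and $\|P_s\|\le1$, so the entries of $\mc D_s$ remain admissible and keep their distances.
\end{remark}

\begin{remarks}\label{facts}
\begin{enumerate}
\item[(i)] For $v\in Q_t$ we have $|y_k^*(v)+c_k(v)|\le1$, $|y_k^*(v)|\le25$, and $|\Psi(v)|\le24$ for each state $\Psi$.
\item[(ii)] Each admissible functional on $F_t$ is within $|\cdot|_t$-distance $1$ of an entry of $\mc D_t$. If $t$ has length $n$, comparison of volumes gives $\#\mc D_t\le49^n$. The set $T_j$ has at most $j$ nodes, each of length less than $j$. So there are at most $D_j-3$ different $j$-states.
\item[(iii)] If $t$ has length at least $L_j$, then each entry of $\mc D_{t[j]}$ is one of the functionals $c_k$ of $t$. Along an infinite branch, each entry of the dictionary of an initial segment equals $c_k$ for infinitely many $k$.
\end{enumerate}
\end{remarks}

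Finally, (S1) yields the following estimates for $w\in\N$ and $x\in c_{00}\setminus\{0\}$:
\begin{align}
\|x\|_w&\le\frac1{m_w}\max\Big\{\sum_{i=1}^d\|E_ix\|_{>w}:\ E_1<\dots<E_d,\ d\le N_w\Big\},\label{upper}\\
\|x\|_w&\le\frac1{m_w}\big(\|x\|+N_w\|x\|_{>\min\supp x}\big).\label{high}
\end{align}
For \eqref{high}, consider the first $i$ in (S1) with $\max E_i\ge\min\supp x$. All later terms have weight greater than $\min\supp x$.

\section{The $\Li$ structure of the branches}

Condition (S2) concerns finitely many nodes and only the weights above that of the system. In this section we extend it to all nodes and deduce that the cubes are uniformly bounded.

Let $v\in Q_t$ and $f\in W_w([1,q])$ with $w\in\N$. At most one vector of $t$ outside $t[q]$ has support meeting $[1,q]$. Therefore (E1) gives
\begin{equation}\label{trunc}
|f(v^{>w})-f((P_{t[q]}v)^{>w})|\le25C/m_w.
\end{equation}

Let $K$ be a system of weight $w$ on $I$, and put $q=\max I$. If $q>w$, we fix a gain and responses of $K$ on $I$, and extend the gain to $T$ by $\alpha(t)=\alpha(t[q])$. If $q\le w$, in particular if $w=\infty$, we put $\alpha=0$ and $\rho_\Psi=0$. We refer to these as \emph{the data} of $K$.

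\begin{lemma}\label{action}
Let $K$ be a system of weight $w$ with data $\alpha,\rho_\Psi$. Let $0\le j<w$, $t\in T$ and $v\in Q_t$, and put $v'=v^{>j}-v^{=w}$. For every $f\in K$ and every $p$-state $\Psi$ with $p\le w$ we have
\[ |f(v')|\le60\,\alpha(t)+2\e_{j+1},\qquad
|\rho_\Psi(v')+\alpha(t)\Psi(v)|\le\gamma_{j+1}\alpha(t)+2\e_{j+1}. \]
\end{lemma}

\begin{proof}[\bf Proof]
By (E1), the vectors of $t$ with weights in $(j,w)$ contribute at most $25\sum_{l>j}m_l^{-1}\le50/m_{j+1}$ to $f(v')$. If $q\le w$, then $f(v^{>w})=0$ and we are done. Otherwise apply \eqref{sa} and \eqref{sb} to $P_{t[q]}v\in Q_{t[q]}$, on which $\Psi$ takes the value $\Psi(v)$, and use \eqref{trunc}. The total absolute error is at most
\[ \e_w+25C/m_w+50/m_{j+1}\le2\e_{j+1}. \qedhere \]
\end{proof}

\begin{proposition}\label{branch}
For every node $t$ and every $v\in Q_t$ we have $\|v\|\le26C$. Every infinite branch of $T$ spans an $\mathscr L_{\infty,234C}$ subspace of $\X$.
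\end{proposition}

\begin{proof}[\bf Proof]
Let $f$ belong to a system of weight $w$. Lemma \ref{action} with $j=0$, together with (E1), gives
\[ |f(v)|\le61+|f(v^{=w})|\le61+25C\le26C. \]
This proves the first assertion. By bimonotonicity $\|y_k^*\|\le1$ on $F_t$, and by admissibility $\|c_k\|\le8$. Hence
\[ \frac1{26C}\|v\|\le\max_k|y_k^*(v)+c_k(v)|\le9\|v\|\qquad(v\in F_t). \]
There are exactly $\dim F_t$ functionals in the middle term. Thus $F_t$ is $234C$-isomorphic to $\ell_\infty^{\dim F_t}$.
\end{proof}

\section{Cells and the feedback construction}

In this section we build a system of prescribed weight from systems of larger weights. We first group the given systems into cells, and then add the cells. The weight $j\in\N$ is fixed throughout, and we write
\[ m=m_j,\qquad D=D_j,\qquad B=60CD,\qquad \tau=2^{-j}/(60C). \]
Observe that $3B/m\le\e_j$.

\begin{definition}{\bf (cells)}
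Let $\xi:T\to\N\cup\{0\}$ be a function, let $j\le p<p'$, and let $\mc P$ be a set of $p$-states. A \emph{cell} on $(p,p']$, for $\xi$ and $\mc P$, consists of functionals $f$ and $h_\Phi$ and of functions $0\le\beta_\Phi\le\beta\le2D$ on $T$. Here $\Phi$ runs over all $p$-states, and the following are required.
\begin{enumerate}
\item[(C1)] There are intervals $E_1<\dots<E_d$ in $(p,p']$, with $d\le D$, and weights $w_i>p$, with $w_{i+1}>\max E_i$, such that all $h_\Phi$ and $h_\Phi+f$ belong to $2\sum_iW_{w_i}(E_i)$.
\item[(C2)] We have $\beta(t)=\beta(t[p'])$, and $\beta$ vanishes on nodes of length less than $L_j$. If $\Phi_{t[p]}=\Psi_{t[p]}$ for some $\Psi\in\mc P$, then $\beta_\Phi(t)=\beta(t)$.
\item[(C3)] If $\xi(t)\notin(p,p']$ and $v\in Q_t$, then
\[ |h_\Phi(v^{>j})+\beta_\Phi(t)\Phi(v)|\le\gamma_j\beta_\Phi(t)+\frac1{2n_j},\qquad
|f(v^{>j})|\le\beta(t)+\frac1{2n_j}. \]
\end{enumerate}
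\end{definition}

Thus, for cells on successive intervals with the same $\xi$, each node is exempt from (C3) at most once. For all $t$, all $v\in Q_t$, all intervals $E$ and $\theta\in\{0,1\}$, condition (C1) and Proposition \ref{branch} give
\begin{equation}\label{crude}
|E(h_\Phi+\theta f)(v^{>j})|+24\beta(t)\le52CD+48D\le B-1.
\end{equation}

For the rest of the section, fix $c>0$ and a block sequence $(x_n)$ satisfying
\begin{equation}\label{hyp}
\|x_n\|\le1,\qquad \|x_n\|_{w_n}>c,\qquad w_n\to\infty,
\end{equation}
where $w_n=\infty$ is allowed. Put $\kappa=1/60$ if all the $w_n$ are even integers, and $\kappa=\tau^2/60$ otherwise.

\begin{lemma}\label{cells}
There is a function $\xi$ with the following property. Let $p\ge j$ and $\eta>0$, and let $\mc P$ be a nonempty set of at most $D-2$ $p$-states. Then there are a cell for $\xi$ and $\mc P$ on some $(p,p']$, and indices $n'<n''$, such that $u=x_{n'}-x_{n''}$ is supported in $(p,p']$ and
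\[ f(u)\ge\kappa c,\qquad |h_\Phi(u)|\le\eta\ \text{ for every $p$-state }\Phi. \]
\end{lemma}

\begin{proof}[\bf Proof]
Choose a system $K_n$ of weight $w_n$ on a subinterval of $\ran x_n$, and $f_n\in\pm K_n$ with $f_n(x_n)>c$. Let $\alpha_n,\rho_{n,\Phi}$ be the data of $K_n$. After passing to a subsequence, the $w_n$ are either all infinite, or finite and strictly increasing. By Ramsey's theorem we may also assume that one of the two cases below holds. Weights of nodes are odd integers, so even or infinite weights fall under the first case.

In each case we shall define, for large $n$, intervals $E_n\supset\ran x_n$ with $\min E_n\to\infty$ and functionals $r_{n,\Phi}\in2W_{w_n}(E_n)$. There are finitely many $p$-states, so the vectors $(r_{n,\Phi}(x_n))_\Phi$ have a convergent subsequence. We can therefore choose arbitrarily large $n'<n''$ such that
\begin{equation}\label{pair}
E_{n'}<E_{n''},\quad w_{n''}>\max E_{n'},\quad
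\max_\Phi|r_{n',\Phi}(x_{n'})-r_{n'',\Phi}(x_{n''})|\le\eta.
\end{equation}

\smallskip
{\bf Case 1.} No node has two of the $w_n$ among its weights.

Let $\xi(t)$ be the $w_n$ which is a weight of $t$, or $0$ if there is none. Put $E_n=\ran x_n$ and $r_{n,\Phi}=\rho_{n,\Phi}$. Choose $n',n''$ as in \eqref{pair}, with $w_{n'}>p$ and $\min E_{n'}>p$. Take $p'\ge\max E_{n''}$, and also $p'\ge w_{n''}$ if this weight is finite. Set
\[ h_\Phi=r_{n',\Phi}+r_{n'',\Phi},\qquad f=f_{n'}/60,\qquad \beta_\Phi=\beta=\alpha_{n'}+\alpha_{n''}. \]
If $\xi(t)\notin(p,p']$, neither $w_{n'}$ nor $w_{n''}$ is a weight of $t$. So (C3) follows from Lemma \ref{action}. The remaining requirements are immediate.

\smallskip
{\bf Case 2.} Any two of the $w_n$ are weights of a common node.

The nodes $\sigma^{-1}(w_n)$ form a chain. Its union is an infinite branch $b=(y_k)$, with weights $l_k$, and $w_n=l_{k_n}$ for an increasing sequence $(k_n)$. Let $\xi(t)$ be the value of $\sigma$ at the longest common initial segment of $t$ and $b$.

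For each $k$ take the system on $I_k=(l_k,\max\supp y_k]$ provided by (E2), with the data $\alpha^k,\rho^k_\Phi$ specified there. Divide its functional $g$ by $g(y_k)\ge1$ and call the result $g_k$. Then $g_k(y_k)=1$, and $g_k$ satisfies the first estimate of Lemma \ref{action} with $\alpha^k$.

By Remarks \ref{facts}(iii) there is a set $S$ of at most $D-2$ indices, with $l_k>p$ for $k\in S$, such that the $c_k$, $k\in S$, list the functionals $\Psi_{b[p]}$, $\Psi\in\mc P$, without repetition. Call a $p$-state $\Phi$ \emph{listed} if $\Phi_{b[p]}=c_k$ for some $k=k(\Phi)\in S$.

Let $E_n$ be the smallest interval containing $\ran x_n$ and $I_{k_n}$, and put
\[ r_{n,\Phi}=\rho^{k_n}_\Phi+\tau^2\big(\rho_{n,\Phi}-\rho_{n,\Phi}(y_{k_n})\,g_{k_n}\big). \]
The bracket vanishes at $y_{k_n}$, so $|r_{n,\Phi}(y_{k_n})|\le1/m_{w_n}$. By (E1), $|\rho_{n,\Phi}(y_{k_n})|\le C$. Choose $n',n''$ as in \eqref{pair}, with $I_{\max S}<E_{n'}$ and $k_{n'}\ge L_j$. Take $p'\ge\max\{\max E_{n''},\,l_{k_{n''}+1}\}$. Let $\chi(t)=1$ if $(y_1,\dots,y_{k_{n''}})\preceq t$, and $\chi(t)=0$ otherwise. Define
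\begin{gather*}
h^0_\Phi=\sum_{k\in S}\rho^k_\Phi+r_{n',\Phi}+r_{n'',\Phi},\qquad f=\tau^2f_{n'}/60,\\
\beta^0=\sum_{k\in S}\alpha^k+\sum_{n\in\{n',n''\}}(\alpha^{k_n}+\tau^2\alpha_n),\qquad \beta=\beta^0+\tau\chi.
\end{gather*}
For listed $\Phi$ put $h_\Phi=h_\Phi^0+\tau g_{k(\Phi)}$ and $\beta_\Phi=\beta$. For the other states put $h_\Phi=h^0_\Phi$ and $\beta_\Phi=\beta^0$.

Condition (C1) holds with the intervals $I_k$ $(k\in S)$, $E_{n'}$ and $E_{n''}$. If $\chi(t)=1$ then $t[p]=b[p]$, and (C2) follows. The assertions about $u$ follow from \eqref{pair} and the choice of $f_{n'}$.

To prove (C3), split the action of each summand of $h_\Phi$, of weight $w$ say, into its action on $v^{>j}-v^{=w}$ and its action on $v^{=w}$. The coefficients of the $g_k$ have modulus at most $\tau$, and $\gamma_{j+1}+60\tau\le\gamma_j$. By Lemma \ref{action}, the sum of the first parts differs from $-\beta^0(t)\Phi(v)$ by at most
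\[ \gamma_j\beta^0(t)+4D\e_{j+1}. \]
If $\xi(t)\le p$, none of the weights involved is a weight of $t$. The second parts then vanish, and $\chi(t)=0$. If $\xi(t)>p'$, then $\chi(t)=1$, and the vectors of $t$ with these weights are the corresponding $y_k$. The second parts of $h^0_\Phi$ then total at most $25D/m_{j+1}$ in modulus. For listed $\Phi$ there is one more term, namely $\tau y^*_{k(\Phi)}(v)$, and
\[ |\tau y^*_{k(\Phi)}(v)+\tau\Phi(v)|=\tau|y^*_{k(\Phi)}(v)+c_{k(\Phi)}(v)|\le\tau\le\gamma_j\tau. \]
Since $4D\e_{j+1}+25D/m_{j+1}\le1/(2n_j)$, the first inequality in (C3) follows. The same splitting gives
\[ |f(v^{>j})|\le\tau^2\alpha_{n'}(t)+C\tau^2\chi(t)+2\e_{j+1}\le\beta(t)+\frac1{2n_j}.\qedhere \]
\end{proof}

\begin{proposition}\label{feedback}{\bf (the feedback construction)}
Assume \eqref{hyp} and let $\eta>0$. There are $i_1<\dots<i_{2n_j}$ such that the vector
\[ u=\sum_{s=1}^{n_j}u_s,\qquad u_s=x_{i_{2s-1}}-x_{i_{2s}}, \]
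is supported beyond $j$ and has the following property. On $I=(j,\max\supp u]$ there is a system of weight $j$, with a member $g$ and with responses $\rho_\Psi$ on $I$, such that
\[ g(u)\ge\frac{\kappa c\,n_j}{2m}-\eta,\qquad |\rho_\Psi(u)|\le\eta\ \text{ for every $j$-state }\Psi. \]
\end{proposition}

\begin{proof}[\bf Proof]
Take $\xi$ from Lemma \ref{cells} and put $p_0=j$. For $s=1,\dots,n_j$ we shall choose a cell $(f^s,h^s_\Phi,\beta^s_\Phi,\beta^s)$ on $(p_{s-1},p_s]$, together with its vector $u_s$.

The members of the system are built at the same time by finitely many \emph{processes}. A process is a triple $(a,\Psi,\theta)$. The \emph{auxiliary} processes have $\theta=0$, any $1\le a\le n_j$ and any $j$-state $\Psi$. The \emph{main} process is $(1,0,1)$. For each $s\ge a$, a process selects a $p_{s-1}$-state $\Phi^s$. We put
\[ \phi_s=\frac1{2m}\sum_{i=a}^s(h^i_{\Phi^i}+\theta f^i),\qquad
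A_s=\frac1{2m}\sum_{i=a}^s\beta^i,\qquad \bar A_s=\min\{1,A_s\}, \]
where empty sums are zero. Write $\gamma=\gamma_j+\theta$, so that $2\le\gamma\le4$. We prove two statements by induction on $s$.
\begin{enumerate}
\item[(I$_s$)] For each process, each $t\in T$ and each $v\in Q_t$,
\[ |\phi_s(v^{>j})+\bar A_s(t)\Psi(v)|\le\gamma\bar A_s(t)+2B/m. \]
\item[(II$_s$)] The functionals $\phi_s$ of all the processes form a system of weight $j$ on $(j,p_s]$.
\end{enumerate}
Suppose that the construction and these statements are complete for all indices below $s$.

\smallskip
{\bf Step 1. The states and the next cell.}
Fix a process with $a\le s$ and a node $r\in T_{p_{s-1}}$. If $A_{s-1}(r)<1$, put $\Phi^s_r=\Psi_{r[j]}$.

If $A_{s-1}(r)\ge1$, then $r$ has length at least $L_j$. By Remarks \ref{facts}(iii), one of its functionals $c_k$ equals $\Psi_{r[j]}$. So $|y_k^*(v)+\Psi(v)|\le1$ on $Q_r$. Consider the functional
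\[ v\longmapsto4\big(\phi_{s-1}(v^{>j})-y_k^*(v)\big)\qquad(v\in F_r). \]
By (I$_{s-1}$) its modulus on $Q_r$ is at most $4(5+1)=24$. By (II$_{s-1}$) its norm is at most $8$. It is therefore admissible, and we let $\Phi^s_r$ be an entry of $\mc D_r$ within $|\cdot|_r$-distance $1$ of it.

For any node $t$ we have $A_{s-1}(t)=A_{s-1}(t[p_{s-1}])$. Using \eqref{trunc} and $25C/m\le1/4$, we obtain for all $v\in Q_t$
\begin{align}
\Phi^s(v)&=\Psi(v) &&\text{if }A_{s-1}(t)<1,\label{phase1}\\
\big|\Phi^s(v)-4\big(\phi_{s-1}(v^{>j})+\Psi(v)\big)\big|&\le6 &&\text{if }A_{s-1}(t)\ge1.\label{phase2}
\end{align}

Let $\mc P$ consist of all $j$-states and of the state $\Phi^s$ of the main process. This set has at most $D-2$ members. Apply Lemma \ref{cells} to it, with $p=p_{s-1}$ and with $\eta/n_j$ in place of $\eta$. This gives the $s$-th cell and the vector $u_s$. By (C2),
\begin{equation}\label{full}
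\beta^s_{\Phi^s}(t)=\beta^s(t)\qquad\text{whenever $\theta=1$ or $A_{s-1}(t)<1$.}
\end{equation}

\smallskip
{\bf Step 2. Proof of (I$_s$).}
Fix a process with $a\le s$, a node $t$ and $v\in Q_t$. Abbreviate
\[ z_i=\phi_i(v^{>j}),\quad \psi=\Psi(v),\quad \psi_i=\Phi^i(v),\quad b_i=\beta^i_{\Phi^i}(t),\quad A_i=A_i(t), \]
and define $\delta_i$ by
\begin{equation}\label{step}
2m(z_i-z_{i-1})=-b_i\psi_i+\delta_i\qquad(a\le i\le s).
\end{equation}
By (C3) and \eqref{full}, $|\delta_i|\le\gamma b_i+1/n_j$ for all but at most one $i$. For the possible exception, \eqref{crude} gives $|\delta_i|\le B-1$. Hence, for every $J\subset[a,s]$,
\begin{equation}\label{errors}
\sum_{i\in J}|\delta_i|\le\gamma\sum_{i\in J}b_i+B.
\end{equation}
Also $|z_i-z_{i-1}|\le B/(2m)$ by \eqref{crude}.

As long as $A_{i-1}<1$, we may sum \eqref{step} and use \eqref{phase1}, \eqref{full} and \eqref{errors} to get
\[ |z_i+A_i\psi|\le\gamma A_i+B/(2m). \]
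This proves (I$_s$) if $A_s<1$. Otherwise let $i^*$ be the first index with $A_{i^*}\ge1$. Then $A_{i^*}\le1+D/m$, so
\[ |z_{i^*}+\psi|\le\gamma+28D/m+B/(2m)\le\gamma+B/m. \]

Suppose that $z_s+\psi>\gamma$. Let $i_0$ be the least index in $[i^*,s]$ such that $z_i+\psi>\gamma$ for all $i\in[i_0,s]$. Either $i_0=i^*$ or $z_{i_0-1}+\psi\le\gamma$. In both cases $z_{i_0}+\psi\le\gamma+B/m$. For $i_0<i\le s$, inequality \eqref{phase2} gives $\psi_i\ge4\gamma-6\ge\gamma$. By \eqref{step} and \eqref{errors} it follows that $z_s-z_{i_0}\le B/(2m)$. Thus $z_s+\psi\le\gamma+2B/m$. The lower bound is symmetric, and (I$_s$) is proved.

\smallskip
{\bf Step 3. Proof of (II$_s$).}
Condition (S1) follows from (C1), since there are at most $Dn_j=N_j$ terms. For (S2), fix an interval $E\subset(j,p_s]$ and put
\[ J=\{i:(p_{i-1},p_i]\subset E\},\qquad \alpha=\min\Big\{1,\frac1{2m}\sum_{i\in J}\beta^i\Big\}. \]
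This function vanishes on nodes of length less than $L_j$.

Consider any process and any $v\in Q_t$. At most two cells meet $E$ without being contained in it. By \eqref{crude} they contribute at most $B/m$ to $E\phi_s(v^{>j})$. By \eqref{step} and \eqref{errors}, the contribution of the cells in $J$ has modulus at most
\[ \frac{28}{2m}\sum_{i\in J}\beta^i(t)+\frac B{2m}. \]
This contribution is also a difference of two numbers $z_i$, each of modulus at most $29$ by (I$_i$). Using the first bound if $\alpha(t)<1$ and the second otherwise, we get
\[ |E\phi_s(v^{>j})|\le60\,\alpha(t)+2B/m. \]
This proves \eqref{sa}.

If $J\neq\emptyset$, let $\rho_\Psi$ be the functional $\phi_s$ of the process $(\min J,\Psi,0)$. For this process $\bar A_{\max J}=\alpha$. Hence (I$_{\max J}$) gives \eqref{sb}, with absolute error at most $3B/m\le\e_j$. If $J=\emptyset$, then $\alpha=0$ and any auxiliary process gives a response. This proves (II$_s$) and completes the induction.

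\smallskip
Finally, restrict the system in (II$_{n_j}$) to $I$, and let $g$ come from the main process. The responses come from auxiliary processes. The required estimates follow from $f^s(u_s)\ge\kappa c$ and $|h^s_\Phi(u_s)|\le\eta/n_j$.
\end{proof}

\section{Exact vectors and the structure of $\X$}

In this section we find exact vectors of every weight in the span of any rational block sequence. Proposition \ref{feedback} is applied three times. The first two applications give averages normed by even weights. For these the constant $\kappa$ does not depend on $j$, which is what the third application needs.

Fix a block sequence of nonzero rational vectors, and let $Y$ be its linear span over the rationals.

\begin{definition}{\bf (averages and rapidly increasing sequences)}
An \emph{$\ell_1^k$ average}, or average of length $k$, is a vector $x=\frac1k\sum_{i=1}^kv_i$ with $v_1<\dots<v_k$, $\|v_i\|\le1$ and $\|x\|>1/3$. A \emph{$j$-RIS} is a block sequence $(x_n)$ of averages of lengths at least $N_j$ such that, for each finite $w>j$, the inequality $\|x_n\|_w>2/m_{j+1}$ holds for at most one $n$.
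\end{definition}

The following estimates are proved in Appendix A.

\begin{lemma}\label{ris}
\begin{enumerate}
\item[(i)] If $x$ is an $\ell_1^k$ average and $N_w\le k$, then $\|x\|_w\le2/m_w$.
\item[(ii)] A block sequence of averages whose lengths tend to infinity has, for each $j$, a subsequence which is a $j$-RIS.
\item[(iii)] If $u$ is a sum, with arbitrary signs, of $2n_j$ distinct terms of a $j$-RIS, then
\[ \|u\|_{>j}\le2,\qquad \|u\|_j\le\frac{4n_j}{m_j},\qquad \|u\|_w\le\frac{5n_j}{m_jm_w}\quad(w<j). \]
\end{enumerate}
\end{lemma}

\begin{lemma}\label{averages}
The set $Y$ contains averages of arbitrarily large length. Moreover, for every sufficiently large $j$ it contains an average $x$ of length $N_{j-1}$, supported beyond $j$, with $\|x\|_j>1/3$.
\end{lemma}

\begin{proof}[\bf Proof]
Take a block sequence $(x_n)$ in $Y$ with $1/2<\|x_n\|\le1$. We claim that a subsequence satisfies \eqref{hyp} for some $c>0$. This is clear unless $\|x_n\|_{>\min\supp x_n}\to0$. In that case \eqref{high} gives $\limsup_n\|x_n\|_w\le1/m_w$ for each finite $w$. Any weights $w_n$ with $\|x_n\|_{w_n}>1/2$ then tend to infinity, and the claim follows.

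Since $4^{-j}m_j\to\infty$, Proposition \ref{feedback} gives, for all $j$ beyond a bound depending only on $c$, successive vectors $u_1,\dots,u_{n_j}\in Y$ such that
\[ \|u_s\|\le2,\qquad \Big\|\sum_{s=1}^{n_j}u_s\Big\|\ge\frac{2n_j}{m_j^2}. \]
We now use James' blocking argument. Put $k=N_{j-1}$, so that $n_j=k^{2m_j}$. For an interval $J$ put $\mu(J)=\|\sum_{s\in J}u_s\|/\#J$. Starting from $[1,n_j]$, split the current interval into $k$ equal parts, and pass to a part if $\mu$ more than doubles on it. Since $\mu\le2$, this stops after at most $2\log_2m_j\le m_j$ steps. The final interval $J$ satisfies $\#J\ge k^{m_j}$ and $\mu(J)\ge2/m_j^2$, and each of its $k$ parts has $\mu\le2\mu(J)$.

Choose a positive rational $\lambda$ such that $x=\lambda\sum_{s\in J}u_s$ has norm in $(1/3,1/2]$. Then $x$ is an $\ell_1^k$ average supported beyond $j$, and $\lambda\le m_j^2/(4k^{m_j})$. This proves the first assertion.

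We may now start from a block sequence $(x_n)$ of averages in $Y$ whose lengths tend to infinity. By Lemma \ref{ris}(i) it satisfies \eqref{hyp} with $c=1/3$. Given a large $j$, pass to a $j$-RIS and repeat the construction of $x$. Lemma \ref{ris}(iii), after restriction to an interval, gives $\|x\|_{>j}\le2\lambda<1/3$. Lemma \ref{ris}(i) gives $\|x\|_w<1/3$ for $w<j$. Consequently $\|x\|_j=\|x\|>1/3$.
\end{proof}

\begin{proposition}\label{existence}
For every $j\in\N$ the set $Y$ contains a $j$-exact vector.
\end{proposition}

\begin{proof}[\bf Proof]
By Lemmas \ref{averages} and \ref{ris}(ii), there is a $j$-RIS in $Y$ which satisfies \eqref{hyp} with $c=1/3$ and with even weights $w_n$. Apply Proposition \ref{feedback}, in which now $\kappa=1/60$, with $\eta=1$. Put
\[ y=\frac{400\,m_j}{n_j}\,u\in Y. \]
Since $n_j\ge4^{m_j}$, Lemma \ref{ris}(iii) gives
\[ \|y\|_{>j}\le\frac{800m_j}{n_j}\le\frac1{m_j},\qquad \|y\|_j\le1600,\qquad \|y\|_w\le\frac{2000}{m_w}\quad(w<j). \]
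This is (E1). Moreover
\[ g(y)\ge\frac{10}9-\frac{400m_j}{n_j}\ge1,\qquad |\rho_\Psi(y)|\le\frac{400m_j}{n_j}\le\frac1{m_j}, \]
which is (E2).
\end{proof}

\begin{theorem}\label{main}
The space $\X$ does not contain $c_0$, and every subspace of $\X$ contains an $\mathscr L_{\infty,\lambda}$ subspace with $\lambda=5\cdot10^5$.
\end{theorem}

\begin{proof}[\bf Proof]
If $\X$ contained $c_0$, some rational block sequence would be equivalent to the unit vector basis of $c_0$. In its span, an average of $k$ successive vectors of the unit ball would have norm $O(1/k)$. This contradicts Lemma \ref{averages}.

Let $Z$ be a subspace of $\X$. By the usual sliding hump and perturbation argument, there is a rational block sequence whose closed span is $1.01$-isomorphic to a subspace of $Z$. Let $Y$ be its rational span. Starting from the empty node, use Proposition \ref{existence} to choose successively vectors $y_k\in Y$ which are $\sigma(y_1,\dots,y_{k-1})$-exact. They form an infinite branch of $T$. Since $1.01\cdot234C<5\cdot10^5$, Proposition \ref{branch} completes the proof.
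\end{proof}

\begin{corollary}
The space $\X$ contains no copy of $\ell_1$, no reflexive subspace and no unconditional basic sequence. Every subspace of $\X$ contains an HI $\Li$ subspace whose dual is isomorphic to $\ell_1$.
\end{corollary}

\begin{proof}[\bf Proof]
An infinite dimensional $\Li$ space is not reflexive and has no finite cotype. Theorem \ref{main} therefore excludes reflexive subspaces and $\ell_1$. By James' theorem \cite{J}, a space with an unconditional basis is reflexive or contains $c_0$ or $\ell_1$. So $\X$ has no unconditional basic sequence.

Gowers' dichotomy \cite{G2} states that every infinite dimensional Banach space contains an unconditional basic sequence or an HI subspace. Hence every subspace of $\X$ contains an HI subspace. By Theorem \ref{main}, the latter contains an $\Li$ subspace $Z$, which is again HI. A separable $\Li$ space not containing $\ell_1$ has dual isomorphic to $\ell_1$ (\cite{LS}; see also \cite[Section 2]{AH}). This applies to $Z$.
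\end{proof}

\begin{remark}
Argyros and Motakis \cite{AM2} suggested that a counterexample to Rosenthal's problem would probably be saturated with spaces having the scalar-plus-compact property. We have not determined whether the $\Li$ subspaces of $\X$ have this property.
\end{remark}

\appendix
\section{Estimates for rapidly increasing sequences}

The estimates of Lemma \ref{ris} are of the kind introduced in \cite{S,GM}. Their proof is short here because weights increase from a functional to its summands in (S1).

\begin{proof}[\bf Proof of Lemma \ref{ris}]
(i) Let $x=\frac1k\sum v_i$, and let $E_1<\dots<E_d$ with $d\le N_w\le k$. At most $k+d$ pairs $(i,s)$ satisfy $\ran v_i\cap E_s\ne\emptyset$. Hence $\sum_s\|E_sx\|\le2$, and \eqref{upper} applies.

(ii) We select the terms inductively. Since $\|x\|_w\le m_w^{-1}\sum_n|x(n)|$, there is $w^*\ge j$ such that all the terms already selected satisfy $\|x\|_w\le2/m_{j+1}$ for finite $w>w^*$. Select the next term with length at least $N_{w^*}$. By (i) it satisfies the same bound for $j<w\le w^*$. Thus no two selected terms violate the bound for the same $w$.

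(iii) For $w>j$ we have $\|u\|_w\le1+4n_j/m_{j+1}\le2$. For an interval $E$, let $r(E)$ be the number of summands of $u$ whose ranges meet $E$. By (i), $\|Eu\|_j\le2r(E)/m_j$. This proves the first two estimates.

Put $b_j=2$ and $b_w=2N_wb_{w+1}$ for $w<j$. We show by downward induction on $w\le j$ that, for every interval $E$,
\[ \|Eu\|_{>w-1}\le2r(E)/m_j+b_w. \]
The case $w=j$ has just been proved. Let $w<j$. If $E_1<\dots<E_d$ are contained in $E$ and $d\le N_w$, then $\sum_ir(E_i)\le r(E)+N_w$. By \eqref{upper} and the inductive hypothesis,
\[ \|Eu\|_w\le\frac1{m_w}\Big(\frac{2(r(E)+N_w)}{m_j}+N_wb_{w+1}\Big)
\le\frac1{m_w}\Big(\frac{2r(E)}{m_j}+b_w\Big). \]
This completes the induction. The last inequality also gives the third estimate, because $r(E)\le2n_j$ and $b_w\le2(2N_{j-1})^{j-1}\le n_j/m_j$.
\end{proof}

\end{document}
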